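\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
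\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[KE metrics on stable varieties of bounded volume]{A J\o rgensen-Thurston theorem for K\"ahler-Einstein metrics on stable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

By the work of J\o rgensen and Thurston \cite{Thu}, the complete hyperbolic $3$-manifolds of volume at most $V$ form a compact set for the geometric topology. The volume is continuous on this set, every cusped manifold is a limit of its Dehn fillings, and these are the only non-trivial limits. In complex geometry, the role of the hyperbolic metric is played by the K\"ahler-Einstein metric that Berman and Guenancia \cite{BG} attached to every \emph{stable pair} $(X,\Delta)$, that is, to every projective semi-log canonical pair with $K_X+\Delta$ ample. It is a K\"ahler metric $\om$ on
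\[X^\circ:=X_{\rm reg}\setminus\Supp\Delta\]
with $\Ric\om=-\om$ and total volume $\vol(X,\Delta):=(K_X+\Delta)^n$.

Stable pairs with \emph{fixed} volume and coefficients are parametrized by a projective moduli space \cite{Kol}. Stable pairs of \emph{bounded} volume are not. Already for surfaces without boundary the volumes accumulate \cite{AL}, so that infinitely many moduli spaces, with unbounded singularities, have to be considered at once. The purpose of this paper is to show that the picture of J\o rgensen and Thurston holds for them in every dimension.

Throughout, $I\subset[0,1]$ is a closed set of rational numbers which contains $0$ and $1$, satisfies the descending chain condition (DCC), and contains $a+b$ whenever $a,b\in I$ and $a+b\le1$. The main examples are $I=\{0,1\}$, which covers stable varieties, and $I=\{1-1/m\}_{m\ge1}\cup\{1\}$. Our main result is a compactness theorem.

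\begin{thma}
Let $(X_j,\Delta_j)$ be a sequence of $n$-dimensional stable pairs with coefficients in $I$ and bounded volume, and let $\om_j$ be their K\"ahler-Einstein metrics. After passing to a subsequence, there is a stable pair $(X,\Delta)$ with coefficients in $I$, possibly disconnected, whose K\"ahler-Einstein metric $\om$ is the limit of the $\om_j$ in the following sense.
\begin{enumerate}
\item $\vol(X_j,\Delta_j)\to\vol(X,\Delta)$.
\item There are open sets $\Omega_j$ exhausting $X^\circ$ and smooth open embeddings $\iota_j:\Omega_j\to X_j^\circ$ such that the pulled-back complex structures and metrics converge in $C^\infty_{\rm loc}$ to those of $(X^\circ,\om)$.
\item For every $p\in X^\circ$, the metric completion of the component of $X_j^\circ$ containing $\iota_j(p)$ converges, in the pointed measured Gromov-Hausdorff topology, to the completion of the component of $X^\circ$ containing $p$. Distinct components of $X^\circ$ move infinitely far apart.
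\end{enumerate}
Moreover $\vol(X_j,\Delta_j)\le\vol(X,\Delta)$ for all $j$.
\end{thma}

When (1), (2) and (3) hold we say that $(X_j,\Delta_j)$ \emph{converges geometrically} to $(X,\Delta)$. No assumption is made on smoothability or on the Cartier index. The limit can have a boundary even if all the $\Delta_j$ are zero \cite{LLL}.

The second result explains how such sequences arise. We call a normal irreducible stable pair an \emph{lc model}. We write $A_E$ for the log discrepancy of a prime divisor $E$, and $\cI_Y$ for the radical ideal of $Y\setminus Y^\circ$. An lc model $(X,\Delta)$ is an \emph{$\ep$-filling} of an lc model $(Y,\Gamma)$ if there is a birational map $Y\dashrightarrow X$ which restricts to an open embedding $Y^\circ\subset X^\circ$ and satisfies
\begin{equation}\tag{F}\label{eq:F}
0\le A_E(X,\Delta)-A_E(Y,\Gamma)\le\ep\,\ord_E\cI_Y\qquad\text{for every prime divisor $E$ over $Y$.}
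\end{equation}
On a curve, replacing a cusp by a cone point of angle $2\pi\ep$ is such a filling.

\begin{thmb}
Given $n$, $v>0$ and $\ep>0$, there is $\eta>0$ such that every $n$-dimensional lc model with coefficients in $I$ and volume in $(v-\eta,v+\eta)$ is an $\ep$-filling of an lc model with coefficients in $I$ and volume exactly $v$.

Consequently, for all $V$ and $\ep$, the $n$-dimensional lc models with coefficients in $I$ and volume at most $V$ are $\ep$-fillings of the members of a single bounded family.
\end{thmb}

In the setting of Theorem A, with $X_j$ normal and irreducible, the proof shows that $X_j$ is an $\ep_j$-filling of a small deformation of $X$, with $\ep_j\to0$. The volumes are equal exactly when this filling is trivial. Conversely, we have the following analogue of the Dehn filling theorem.

\begin{thmc}
Let $(Y,\Gamma)$ be an lc model. For each $j$, choose a non-empty finite set $\Sigma_j$ of prime divisors over $Y$ and rational numbers $\alpha_j(E)$, $E\in\Sigma_j$, with $A_E(Y,\Gamma)<\alpha_j(E)\le1$. Assume that $\alpha_j(E)\to A_E(Y,\Gamma)$ for each $E$ which belongs to infinitely many $\Sigma_j$. Then, for $j$ large, the pluricanonical forms
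\[s\in H^0(Y,m(K_Y+\Gamma))\quad\text{with}\quad\ord_Es\ge m(\alpha_j(E)-1)\ \text{ for all }E\in\Sigma_j\]
make up the log canonical ring of an lc model $(X_j,\Delta_j)$. It is an $\ep_j$-filling of $(Y,\Gamma)$ with $\ep_j\to0$, it has strictly smaller volume, and it converges geometrically to $(Y,\Gamma)$.
\end{thmc}

The proofs have an algebraic and an analytic part. In the first one we describe the log canonical rings of the $X_j$ by conditions along monomial valuations on a fixed family, and pass to the limit in these conditions. In the second one we prove that fillings of the fibres of a stable family converge to the central fibre. The main point there is a lower bound for the potentials which does not see the singularities of $X_j$. We obtain it by projecting the fibres to $\PP^n$ and solving an auxiliary Monge-Amp\`ere equation on that fixed manifold.

Two recent inputs should be singled out. First, Theorems A, B and C use the existence of log canonical models for log canonical pairs of log general type. For $n\le4$ this is due to Fujino \cite{Fuj}. For $n\ge5$ we rely on the preprints \cite{OA1,OA2}. The analytic Theorem \ref{thm:an} and Corollary \ref{cor:fam} do not use this input. Second, assertion (3) of geometric convergence uses the RCD property proved in the preprint of Fu and Song \cite{FS}, which builds on \cite{Sz,GSS}.

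\subsection*{Further comparison with previous results}

\subsubsection*{K\"ahler-Einstein manifolds}
For smooth surfaces, compactness without loss of volume is due to Cheeger and Tian \cite{CT}. Song \cite{Song} treated one-parameter smoothings in all dimensions, and Song, Sturm and Wang \cite{SSW} proved the compactness theorem for smooth $X_j$. See also \cite{DGG} for estimates in families. Smooth canonically polarized manifolds of bounded volume form a bounded family, so no filling occurs in these works. The use of a toroidal model and of logarithmic barriers to bound potentials in a family comes from them.

\subsubsection*{Fillings}
The convergence of cone metrics to cusp metrics along a smooth divisor was proved by Guenancia \cite{Gue}. Lee, Li and Liu \cite{LLL} recently proposed the analogy with Dehn filling. They proved smooth and Gromov-Hausdorff convergence for a class of fillings of surfaces which includes the examples of Alexeev and Liu, with convergence in orbifold charts as well. Theorem C gives geometric convergence for arbitrary lc models in all dimensions. Theorems A and B show that fillings and deformations account for all sequences of bounded volume.

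\subsubsection*{Volumes}
The set of volumes satisfies the DCC by Hacon, McKernan and Xu \cite{HMX2}, and it is closed by \cite{AL} for surfaces and \cite{Fil} in general. We use the boundedness theorems of \cite{HMX1,HMX2,HMX3} and do not reprove them. The reduction to monomial valuations and the passage to a limit of coefficients in \S\ref{sec:seq} follow the method of \cite{HMX1}. What we add to it is the two-sided inequality \eqref{eq:F}, which is what the analysis needs.

\subsection*{Organization of the paper}
\begin{itemize}
\item \S\ref{sec:prelim}: We state the results that we use, and reduce geometric convergence to (1) and (2).
\item \S\ref{sec:fill}: We give a valuative criterion for being a filling.
\item \S\ref{sec:seq}: We construct the limit of a sequence of bounded volume and prove Theorem B.
\item \S\ref{sec:conv}: We prove the convergence of the metrics, and Theorems A and C.
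\item \S\ref{sec:app}: We give applications to moduli, to the thick-thin decomposition and to volumes.
\item \S\ref{sec:outlook}: We mention a question left open.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection*{Stable pairs}
Boundaries have rational coefficients, and we write $L_X=K_X+\Delta$. The normalization of a stable pair, with the conductor added to the boundary, is a disjoint union of lc models. We call them its \emph{components}. Normalizing changes neither $X^\circ$ nor the volume.

We view elements of $H^0(X,mL_X):=H^0(X,\lfloor mL_X\rfloor)$ as rational $m$-canonical forms. For such a form $s$ and a prime divisor $E$ over $X$, let $\ord_Es$ be the order of $s$ on a smooth model containing $E$, and set $\nu_E(s):=\ord_Es+m$. If $mL_X$ is Cartier and $\dv(s)$ is the zero divisor of $s$ as a section of that line bundle, then
\begin{equation}\label{eq:nu}
\nu_E(s)=mA_E(X,\Delta)+\ord_E\dv(s).
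\end{equation}
In particular, if $mL_X$ is globally generated,
\begin{equation}\label{eq:min}
A_E(X,\Delta)=\tfrac1m\min\{\nu_E(s):s\in H^0(X,mL_X)\}.
\end{equation}

\subsection*{Results from birational geometry}
We fix the dimension $n$.

\medskip\noindent\textbf{(B1)} \cite[Theorem 3.1]{HMX1}, \cite[Theorem 1.3]{HMX2}, \cite[Theorem 1.1]{HMX3}. The lc models with coefficients in $I$ have volume at least $v_0=v_0(n,I)>0$. Those of a given volume form a bounded family. Those of volume at most $V$ are log birationally bounded. This means that there is a projective family $(\cZ,\cB)\to T$, with $T$ of finite type and $\cB$ reduced, such that each of them admits a birational map $Z_t\dashrightarrow X$ for which $B_t$ contains the strict transform of $\Delta$ and all contracted divisors.

\medskip\noindent\textbf{(B2)} \cite[Theorem 1.8]{HMX1}. In a log smooth projective family of pairs with coefficients in $[0,1]$, the volume of the log canonical divisor is constant.

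\medskip\noindent\textbf{(B3)} A projective log canonical pair with big log canonical divisor has a log canonical model. For $n\le4$ see \cite{Fuj}. In general this follows from the existence of minimal models \cite{OA1} and log abundance \cite{OA2}.

\medskip\noindent\textbf{(B4)} \cite[Chapter 4]{Kol}. Stable families $f:(\cY,\cD)\to S$ over reduced bases are preserved by base change. When $S$ is smooth and $L:=K_{\cY/S}+\cD$ is $\Q$-Cartier and $f$-ample, the family is stable if and only if $(\cY,\cD+f^*H)$ is semi-log canonical for every simple normal crossings (snc) divisor $H\subset S$. After a generically finite base change, a stable family over a variety extends to a stable family over a smooth projective variety.

\medskip
We denote the fibres by $(Y_t,\Gamma_t)$. Their volume is constant, and their coefficients are sums of coefficients of $\cD$. The open set where $f$ is smooth and which avoids $\Supp\cD$ is denoted by $\cY^\circ$. Its fibres are the $Y_t^\circ$.

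A sequence $(t_j)$ in a variety $T$ is \emph{generic} if each proper Zariski closed subset contains $t_j$ for only finitely many $j$. Any sequence in a scheme of finite type has a subsequence which is generic in some subvariety: take a minimal closed set containing infinitely many terms. Up to discarding finitely many terms, genericity is preserved by shrinking $T$ and by lifting to a generically finite cover.

\subsection*{K\"ahler-Einstein metrics}
We use $\ddc=\frac i{2\pi}\partial\bar\partial$ and additive notation for metrics on line bundles. A weight $\phi$ on $L_X$ defines a volume form $e^\phi$ on $X^\circ$.

\begin{theo}[{\cite[Theorem C and \S\S4.3--4.6]{BG}}]\label{thm:BG}
Let $(X,\Delta)$ be an lc model and $\phi^0$ a smooth weight on $L_X$. There is a unique psh weight $\phi=\phi^0+\vp$ on $L_X$ such that $(\ddc\phi)^n=e^\phi$ and $\int e^\phi=\vol(X,\Delta)$. It is smooth on $X^\circ$, where $\om=\ddc\phi$ is a K\"ahler metric. On some log resolution there is an effective divisor $\{\sigma=0\}$ lying over $X\setminus X^\circ$ such that, for every $\delta>0$,
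\[\delta\log|\sigma|^2-C_\delta\le\vp\le C.\]
\end{theo}

For a stable pair one applies this to each component. Lengths are measured with the Riemannian metric $g$ of $2\pi\om$, which satisfies $\Ric g=-g$.

\begin{theo}[{\cite[Theorem 1.1 and Lemma 2.1]{FS}}]\label{thm:FS}
For an lc model, the completion of $(X^\circ,g)$ with its Riemannian measure is a non-collapsed ${\rm RCD}(-1,2n)$ space, homeomorphic to the klt locus of $(X,\Delta)$. There are functions $\chi_k\in C_c^\infty(X^\circ,[0,1])$, eventually equal to $1$ on each compact set, with $\|\nabla\chi_k\|_{L^2}\to0$.
\end{theo}

\subsection*{Geometric convergence}
The following is a variant of \cite[Lemma 2.2]{FS} in which the limit may be disconnected.

\begin{prop}\label{prop:GH}
For a sequence of stable pairs, assertions {\rm(1)} and {\rm(2)} of Theorem A imply assertion {\rm(3)}.
\end{prop}

\begin{proof}
Let $M$ be the component of $X^\circ$ containing $p$. By (2), the unit balls centred at $\iota_j(p)$ have volume bounded from below. By Theorem \ref{thm:FS} and the compactness of the RCD class \cite{GMS}, any subsequence has a further subsequence along which the pointed completions converge to an RCD space $(Z,d,\mathfrak m)$. We may assume that each component of $X^\circ$ either stays at bounded distance from $\iota_j(p)$ or goes to infinity. Let $M'\supset M$ be the union of the components of the first kind.

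For $x\in M'$, a ball of small fixed radius around $\iota_j(x)$ lies in the image of $\iota_j$. Hence the $\iota_j$ subconverge to an open embedding $M'\subset Z$ which is locally isometric and preserves the measure. By (1) and (2), the complement of $\iota_j(K)$ has arbitrarily small volume when the compact set $K\subset X^\circ$ and $j$ are large. So $\mathfrak m(Z\setminus M')=0$.

Let $u$ be a bounded function on $M$ which is $1$-Lipschitz for the length distance $d_M$, and extend it by zero to $Z$. The functions $\chi_ku$ are Lipschitz on $Z$, they converge to $u$ in $L^2$, and $|\nabla(\chi_ku)|\le1+\|u\|_\infty|\nabla\chi_k|$. Thus $u\in W^{1,2}(Z)$ and $|\nabla u|\le1$. By the Sobolev-to-Lipschitz property of RCD spaces, $u|_{M'}$ is $1$-Lipschitz for $d$. Taking for $u$ a large constant gives $M'=M$. Taking $u=\min(d_M(x,\cdot),R)$ gives $d=d_M$ on $M$. As $M$ has full measure it is dense, so $Z$ is its completion.
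\end{proof}

\section{Fillings of lc models}\label{sec:fill}

\subsection{Rings defined by monomial valuations}
Let $Z$ be a projective manifold and $B$ a reduced snc divisor. Let $\Lambda$ be the set of prime divisors $E$ over $Z$ with $A_E(Z,B)=0$. These are the monomial valuations: each one is given by a stratum of $B$, of some codimension $r$, and a primitive vector $w\in\Z_{>0}^r$. We denote it simply by $w$ and put $|w|=\sum w_i$. Only finitely many $w\in\Lambda$ have $|w|$ below a given bound.

For $s\in H^0(Z,m(K_Z+B))$, the number $\nu_w(s)$ is the $w$-weighted order of $s$ along the stratum. This gives the first two of the following facts. The third holds because the log discrepancies of $(Z,B)$ are integers.
\begin{enumerate}
\item[(i)] If $w,w'$ belong to the same stratum and $w\le w'$ componentwise, then $\nu_w(s)\le\nu_{w'}(s)$.
\item[(ii)] If $s$ vanishes along $B$, then $\nu_w(s)\ge|w|$.
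\item[(iii)] If $E\notin\Lambda$, then $A_E(Z,B)\ge1$ and $\nu_E(s)\ge m$.
\end{enumerate}

To a function $a:\Lambda\to[0,1]$ we attach the graded ring $R(a)$ with pieces
\[R_m(a):=\{s\in H^0(Z,m(K_Z+B)):\ \nu_w(s)\ge m\,a(w)\text{ for all }w\in\Lambda\}.\]
We say that $a$ \emph{defines} an lc model $(X,\Delta)$ birational to $Z$ if $R_m(a)=H^0(X,mL_X)$ for all $m$. In that case $a(w)\le A_w(X,\Delta)$, by \eqref{eq:min}.

\begin{lemm}\label{lem:def}
Let $Z\dashrightarrow X$ be a birational map to an lc model, and assume that $B$ contains the strict transform of $\Delta$ and all contracted divisors. Set $a(w)=A_w(X,\Delta)$ if $w$ is a divisor on $X$, and $a(w)=0$ otherwise. Then $a$ defines $(X,\Delta)$.
\end{lemm}

\begin{proof}
A form $s$ lies in $H^0(X,mL_X)$ if and only if $\nu_E(s)\ge mA_E(X,\Delta)$ for all divisors $E$ on $X$. Since the pair is log canonical, such a form has $\nu_E(s)\ge0$ for every $E$ over $X$. It has no pole along a divisor of $Z$ outside $B$, because that is a divisor on $X$ outside $\Delta$. Hence $s\in R_m(a)$. Conversely, if $s\in R_m(a)$, the required inequality holds by definition when $E\in\Lambda$, and by (iii) otherwise.
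\end{proof}

\subsection{A criterion}
The next result says that conditions imposed along valuations with $|w|$ large can only produce small fillings.

\begin{prop}\label{prop:crit}
Suppose that $a$ defines $(Y,\Gamma)$. Let $l$ be such that $lL_Y$ is very ample and $\cI_Y\otimes\mathcal O(lL_Y)$ is globally generated, and let $\ep\in(0,1/l)$ be rational. Let $a':\Lambda\to[0,1]$ satisfy $R(a')\subset R(a)$ and
\[a'(w)\le A_w(Y,\Gamma)+\ep\qquad\text{whenever }|w|\le l+1/\ep.\]
Then $R_m(a')$ gives a birational map for $m$ large and divisible. If $a'$ defines an lc model $(X,\Delta)$, then the latter is an $\ep$-filling of $(Y,\Gamma)$, and
\[(1-l\ep)^n\vol(Y,\Gamma)\le\vol(X,\Delta)\le\vol(Y,\Gamma).\]
\end{prop}

\begin{proof}
Put $b(w)=A_w(Y,\Gamma)$, $c(w)=\ord_w\cI_Y$ and $\Theta=H^0(Y,\cI_Y\otimes\mathcal O(lL_Y))$. Any divisor of log discrepancy less than $1$ has its centre outside $Y^\circ$. By \eqref{eq:nu}, a section $\theta\in\Theta$ therefore has $\nu_E(\theta)>0$ for every $E$. So it vanishes along $B$ as a section of $l(K_Z+B)$, and $\nu_w(\theta)\ge|w|$ by (ii). Minimizing over $\theta$, we get
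\begin{equation}\label{eq:izumi}
l\,b(w)+c(w)\ge|w|.
\end{equation}
We claim that $a'\le b+\ep c$. This is clear where $b(w)\ge1$. If $b(w)<1$, then $c(w)\ge1$, so the claim follows from the hypothesis when $|w|\le l+1/\ep$. For larger $|w|$, \eqref{eq:izumi} gives $\ep c(w)\ge1$.

Let $m$ be large and divisible. By the claim and \eqref{eq:nu},
\begin{equation}\label{eq:sand}
\Theta^{\ep m}\cdot H^0(Y,(1-l\ep)mL_Y)\ \subset\ R_m(a')\ \subset\ H^0(Y,mL_Y).
\end{equation}
The divisor $(1-l\ep)mL_Y$ is very ample. Hence $R_m(a')$ has no base point on $Y^\circ$ and embeds each open set $\{\theta\ne0\}$, $\theta\in\Theta$.

Assume now that $a'$ defines $(X,\Delta)$. The left-hand side of \eqref{eq:sand} generates $\cI_Y^{\ep m}\otimes\mathcal O(mL_Y)$. So \eqref{eq:min} and \eqref{eq:sand} give \eqref{eq:F}. The volume bounds follow by counting dimensions in \eqref{eq:sand}. The map $Y^\circ\to X$ is a quasi-finite birational morphism, hence an open embedding by Zariski's main theorem. Its image avoids $\Delta$, because \eqref{eq:F} is an equality for divisors meeting $Y^\circ$.
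\end{proof}

If $(X,\Delta)$ is a filling of $(Y,\Gamma)$, then on a common resolution $p:\widetilde Y\to X$, $q:\widetilde Y\to Y$ we have
\begin{equation}\label{eq:G}
q^*L_Y=p^*L_X+G,\qquad G=\sum_E\big(A_E(X,\Delta)-A_E(Y,\Gamma)\big)E\ \ge\ 0.
\end{equation}
Subtracting a non-zero effective divisor from a nef and big divisor strictly decreases the volume \cite[Theorem A]{FKL}. Hence $\vol(X,\Delta)<\vol(Y,\Gamma)$ unless $G=0$, in which case the two pairs are isomorphic.

\section{Sequences of bounded volume}\label{sec:seq}

\subsection{The limit family}

\begin{prop}\label{prop:seq}
Let $(X_j,\Delta_j)$ be $n$-dimensional lc models with coefficients in $I$ and bounded volume. After passing to a subsequence, there exist
\begin{itemize}
\item a stable family $(\cY,\cD)\to S$ over a smooth projective variety, with coefficients in $I$, whose general fibre is an lc model,
\item a generic sequence $(t_j)$ in $S$, and numbers $\ep_j\to0$,
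\end{itemize}
such that $(X_j,\Delta_j)$ is an $\ep_j$-filling of $(Y_{t_j},\Gamma_{t_j})$. Moreover $\vol(X_j,\Delta_j)$ tends to the volume of the fibres.
\end{prop}

\begin{proof}
We split the proof into four steps.

\smallskip\noindent\textbf{Step 1.} \emph{A fixed set of valuations.}
Let $(\cZ,\cB)\to T$ and $t_j\in T$ be given by (B1). We may assume that $T$ is a variety and that $(t_j)$ is generic. We take a log resolution, add its exceptional divisors to $\cB$, shrink $T$ and pass to a finite cover. The family is then log smooth, and $\cZ$ and all strata of $\cB$ have irreducible fibres over $T$. Thus the sets $\Lambda$ of all the fibres are identified. We write $R(t,a)$ for the ring attached to $a$ on $(Z_t,B_t)$.

By Lemma \ref{lem:def}, $(X_j,\Delta_j)$ is defined on $Z_{t_j}$ by a function $a_j:\Lambda\to1-I$.

\smallskip\noindent\textbf{Step 2.} \emph{The limit function.}
The set $\Lambda$ is countable, and every sequence in $1-I$ has a non-increasing subsequence. By a diagonal argument we may assume that, for each $w$, the sequence $a_j(w)$ is eventually non-increasing. Its limit $a(w)$ lies in $1-I$, since $I$ is closed.

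By Dickson's lemma, every subset of a finite product of well-ordered sets has finitely many minimal elements, and each of its elements dominates one of them. We apply this, for each stratum, to the points $(w,1-a(w))\in\Z_{>0}^r\times I$. We get a finite set $\Lambda_0\subset\Lambda$ such that each $w\in\Lambda$ admits some $w_0\in\Lambda_0$ on the same stratum with $w_0\le w$ and $a(w_0)\ge a(w)$. By (i), the ring $R(t,a)$ is cut out by the conditions indexed by $\Lambda_0$. For $j$ large we have $a_j\ge a$ on $\Lambda_0$, and therefore
\begin{equation}\label{eq:incl}
R(t_j,a_j)\subset R(t_j,a).
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{The limit pair.}
Blowing up strata, we obtain a log smooth family $(\cZ',\cB')\to T$ on which each $w\in\Lambda_0$ appears as a component $E_w$ of the reduced total transform $\cB'$ of $\cB$. Set
\[\Phi:=\cB'-\sum_{w\in\Lambda_0}a(w)E_w.\]
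Its coefficients are in $I$, and $H^0(Z'_t,m(K_{Z'_t}+\Phi_t))=R_m(t,a)$ for all $t$ and $m$. By \eqref{eq:incl}, the divisor $K_{Z'_t}+\Phi_t$ is big for $t=t_j$, hence for all $t$ by (B2).

By (B3), applied over $\overline{\CC(T)}\simeq\CC$, the generic fibre has a log canonical model. We spread it out and shrink $T$. This gives a stable family $(\cY,\cD)\to T$ with coefficients in $I$, whose fibre $(Y_t,\Gamma_t)$ is the log canonical model of $(Z'_t,\Phi_t)$. In other words, $a$ defines $(Y_t,\Gamma_t)$.

\smallskip\noindent\textbf{Step 4.} \emph{Conclusion.}
After shrinking $T$ again, the reduced scheme $\cY\setminus\cY^\circ$ has reduced fibres. Hence a single integer $l$ satisfies the assumption of Proposition \ref{prop:crit} for all $t$. Fix a rational $\ep\in(0,1/l)$. For $j$ large and each of the finitely many $w$ with $|w|\le l+1/\ep$, we have
\[a_j(w)\le a(w)+\ep\le A_w(Y_{t_j},\Gamma_{t_j})+\ep.\]
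Together with \eqref{eq:incl}, this allows us to apply Proposition \ref{prop:crit}. It shows that $(X_j,\Delta_j)$ is an $\ep$-filling of $(Y_{t_j},\Gamma_{t_j})$, and that the ratio of the volumes lies in $[(1-l\ep)^n,1]$. As $\ep$ is arbitrary, it only remains to extend the family over a smooth projective base by (B4), and to lift the $t_j$.
\end{proof}

\subsection{Proof of Theorem B}
Suppose that the first assertion fails. Then there are lc models with volumes tending to $v$, none of which is an $\ep$-filling of an lc model of volume $v$ with coefficients in $I$. This contradicts Proposition \ref{prop:seq}, because the fibres of the family obtained there have volume $v$.

For the second assertion, cover $[v_0,V]$ by finitely many of the intervals $(v-\eta,v+\eta)$. By (B1), the lc models whose volume is one of their centres form a bounded family. \qed

\section{Convergence of the K\"ahler-Einstein metrics}\label{sec:conv}

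\subsection{Statement of the convergence theorem}

\begin{theo}\label{thm:an}
Let $f:(\cY,\cD)\to S$ be a stable family over a smooth variety, whose general fibre is an lc model. Let $(t_j)$ be a generic sequence converging to a point $0\in S$. If $(X_j,\Delta_j)$ is an $\ep_j$-filling of $(Y_{t_j},\Gamma_{t_j})$ and $\ep_j\to0$, then $(X_j,\Delta_j)$ converges geometrically to $(Y_0,\Gamma_0)$.
\end{theo}

The base may be a point, and the central fibre may be reducible. We write $Y_j=Y_{t_j}$ and denote by $v$ the volume of the fibres. We may assume that $S$ is affine. Since $Y_j^\circ\subset X_j^\circ$, the K\"ahler-Einstein weight $\phi_j$ of $(X_j,\Delta_j)$ restricts to a smooth weight on the canonical bundle of $Y_j^\circ$. We shall show that it converges to the K\"ahler-Einstein weight $\phi_0$ of $(Y_0,\Gamma_0)$.

\subsection{An integral bound}
This is the step where the stability of the family is used.

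\begin{lemm}\label{lem:int}
Let $\phi^0$ be a continuous weight on $L=K_{\cY/S}+\cD$, and let $\mu_t$ be the measure $e^{\phi^0}$ on $Y_t^\circ$. Let $\theta\ne0$ be a section of a Cartier multiple of $L$ which vanishes on $\cY\setminus\cY^\circ$. There is a dense Zariski open set $S^\circ\subset S$ such that, for every $\delta>0$ and every compact set $K\subset S$,
\[\sup_{t\in K\cap S^\circ}\int_{Y_t^\circ}|\theta|^{2\delta}\mu_t<\infty.\]
\end{lemm}

\begin{proof}
By weak toroidalization \cite[Theorem 1.1]{ADK}, there are proper birational morphisms $\cY'\to\cY$ and $S'\to S$ from smooth varieties, snc divisors $\cB\subset\cY'$ and $H\subset S'$, and a toroidal morphism $f':(\cY',\cB)\to(S',H)$ lifting $f$, such that $\cY'\setminus\cB$ maps isomorphically onto an open subset of $\{\theta\ne0\}$. Since $f'$ is toroidal, the sheaf
\[\cE:=\Omega^1_{\cY'}(\log\cB)\big/f'^*\Omega^1_{S'}(\log H)\]
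is locally free of rank $n$, with $\det\cE=K_{\cY'}+\cB-f'^*(K_{S'}+H)$. By (B4), the pull-back of $(\cY,\cD)$ to $S'$ remains log canonical when the inverse image of $H$ is added to the boundary. This means that $\det\cE$ is the pull-back of $L$ plus an effective $\Q$-divisor $N$ supported on $\cB$.

We take for $S^\circ$ an open set over which $S'\to S$ is an isomorphism and $Y'_t\setminus\cB$ is dense in $Y_t$. By properness, it is enough to bound the integrals near a given point $y\in\cY'$.

Choose regular functions $x_i$ which form coordinates at $y$, with $\cB=\{x_1\cdots x_r=0\}$. Put $\eta_i=dx_i/x_i$ for $i\le r$, and $\eta_i=dx_i$ for $i>r$. If $\Omega$ generates $\det\cE$ near $y$, then on the fibres
\[|\theta|^{2\delta}\mu_t\le C\prod_{i\le r}|x_i|^{2c_i}\,|\Omega|^2,\]
where $c_i\ge0$ is the coefficient of $\{x_i=0\}$ in $N+\delta\dv(\theta)$. Let $J=\{i\le r:c_i=0\}$.

We claim that \emph{the $\eta_i$ with $i\notin J$ generate $\cE$ at $y$.} Equivalently, the residue map
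\[f'^*\Omega^1_{S'}(\log H)\longrightarrow\CC^J\]
is surjective at $y$. In a standard local frame of $\Omega^1_{S'}(\log H)$, the matrix of this map is constant along the stratum $\{x_i=0,\ i\in J\}$. Indeed, its non-zero entries are the multiplicities of the divisors $\{x_i=0\}$ in the pull-backs of the components of $H$. So we may test surjectivity at a nearby point $y'$ of this stratum which lies on no other component of $\cB$.

At $y'$ the section $\theta$ does not vanish. Thus $y'$ maps into $\cY^\circ$, where we can choose fibre coordinates $z_1,\dots,z_n$. As $y'\notin\Supp N$, the form $dz_1\wedge\dots\wedge dz_n$ generates $\det\cE$ at $y'$. Hence $\Omega^1_{\cY'}(\log\cB)$ is spanned at $y'$ by the $dz_i$ and by $f'^*\Omega^1_{S'}(\log H)$. The $dz_i$ have no residues, and the claim follows.

Choose a set $Q$ of $n$ indices outside $J$ such that $\bigwedge_{i\in Q}\eta_i$ generates $\det\cE$ on a small neighbourhood $P$ of $y$. On $P$ we get
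\[|\theta|^{2\delta}\mu_t\le C\prod_{i\in Q,\ i\le r}|x_i|^{2c_i-2}\ \Big|\bigwedge_{i\in Q}dx_i\Big|^2,\]
and all the $c_i$ occurring here are positive. The rational map $((x_i)_{i\in Q},f')$ is \'etale on $P\setminus\cB$, so the cardinality of its fibres there is at most its degree. The integral over $Y'_t\cap P$ is therefore bounded by this degree times a convergent integral over a polydisc of $\CC^n$, which does not depend on $t$.
\end{proof}

\subsection{The equation on the nearby fibres}
Fix $y\in Y_0^\circ$, and one more point in each connected component of $Y_0^\circ$. Let $lL$ be very ample, and let $\sigma_0,\dots,\sigma_n$ be general sections of it. After shrinking $S$ around $0$, they define a morphism $\pi:\cY\to\PP^n$ which is finite on each fibre, and \'etale on $Y_0$ at the chosen points. We set
\[\phi^0=\frac1l\log\sum|\sigma_i|^2,\qquad\alpha=\frac1l\om_{FS},\qquad\beta=\ddc\phi^0=\pi^*\alpha,\qquad\mu_t=e^{\phi^0}|_{Y_t^\circ}.\]

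Choose $\theta\in H^0(\cY,kL)$ which vanishes on $\cY\setminus\cY^\circ$ and on the fibrewise ramification locus of $\pi$, but not at the chosen points. From now on $t$ stays in a compact neighbourhood of $0$, and we scale $\theta$ so that
\[\rho:=\frac1k\log|\theta|^2_{\phi^0}\le0.\]
Let $\mathcal U=\{\theta\ne0\}$, with fibres $U_t$, and write $U_j=U_{t_j}$, $\mu_j=\mu_{t_j}$. On $\mathcal U$ we have $\beta+\ddc\rho=0$. The set $U_0$ is dense in $Y_0$.

Write $\mu_t=F\beta^n$ on $U_t$. Up to a constant factor, $1/F$ is the squared norm of the fibrewise Wronskian $W$ of the $\sigma_i$, which is a nowhere vanishing algebraic section of $((n+1)l+1)L$ on $\mathcal U$. The product of $W^{-l}$ with a power of $\theta$ extends to $\cY$. Hence, for some $N_0\ge0$,
\begin{equation}\label{eq:loj}
F\le Ce^{-N_0\rho}.
\end{equation}

Let $\psi_j=\phi_j-\phi^0$ on $U_j$, and $\vp_0=\phi_0-\phi^0$ on $U_0$. These functions are smooth, and
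\begin{align}
(\beta+\ddc\psi_j)^n&=e^{\psi_j}\mu_j,&\int_{U_j}e^{\psi_j}\mu_j&=\vol(X_j,\Delta_j)\le v,\label{eq:MAj}\\
(\beta+\ddc\vp_0)^n&=e^{\vp_0}\mu_0,&\int_{U_0}e^{\vp_0}\mu_0&=v.\label{eq:MA0}
\end{align}
Theorem \ref{thm:BG}, applied to the components of $Y_0$, gives a constant $C_0>0$ with
\begin{equation}\label{eq:C0}
\rho-C_0\le\vp_0\le C_0.
\end{equation}

We also have a non-uniform lower bound for $\psi_j$. On a common resolution of $X_j$ and $Y_j$, the divisor $G$ of \eqref{eq:G} satisfies $G\le\ep_jq^*\dv(\theta)$, by \eqref{eq:F}. If $\sigma_G$ is its defining section and $\vp_j$ is the potential of $\phi_j$ with respect to a smooth weight on $L_{X_j}$, then $\psi_j-\vp_j-\log|\sigma_G|^2$ is bounded. The inverse image of $X_j\setminus X_j^\circ$ is contained in $\{\theta=0\}$. So Theorem \ref{thm:BG} yields
\begin{equation}\label{eq:apriori}
\psi_j\ge\delta\rho-C_{j,\delta}\qquad\text{for every }\delta>k\ep_j.
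\end{equation}

\subsection{Uniform estimate}
We now remove the dependence on $j$ in \eqref{eq:apriori}.

\begin{prop}\label{prop:low}
For every $\delta\in(0,1)$ there is $C_\delta$ such that $\psi_j\ge\delta\rho-C_\delta$ on $U_j$ for all large $j$.
\end{prop}

\begin{proof}
The constants below may depend on $\delta$ but not on $j$. Let $g_j$ be the density of $\pi_*(e^{\delta\rho}\mu_j)$ with respect to $\alpha^n$, that is,
\[g_j(z)=\sum_{x\in U_j,\ \pi(x)=z}e^{\delta\rho(x)}F(x).\]
The number of terms is at most the degree of $\pi|_{Y_j}$, which is independent of $j$. Choose $p>1$ with $(p-1)N_0\le\delta/2$. By \eqref{eq:loj} and Lemma \ref{lem:int}, which applies for $j$ large because $(t_j)$ is generic,
\[\int_{\PP^n}g_j^p\,\alpha^n\le C\int_{U_j}e^{p\delta\rho}F^{p-1}\mu_j\le C\int_{U_j}e^{\delta\rho/2}\mu_j\le C.\]
By Ko\l odziej's theorem \cite{Kolo} on $\PP^n$, there are continuous $\alpha$-psh functions $u_j$ with
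\[(\alpha+\ddc u_j)^n=c_j(1+g_j)\alpha^n,\qquad-C\le u_j\le0.\]
The normalizing constants satisfy $c_j\ge c>0$.

On $U_j$, consider $\chi_j:=(1-\delta)\,u_j\circ\pi+\delta\rho-C_1$. Since $\beta+\ddc\rho=0$, we have $\beta+\ddc\chi_j=(1-\delta)\pi^*(\alpha+\ddc u_j)$. As $\pi$ is \'etale on $U_j$ and $g_j\circ\pi\ge e^{\delta\rho}F$, it follows that
\[(\beta+\ddc\chi_j)^n\ge(1-\delta)^nc\,e^{\delta\rho}\mu_j\ge e^{\chi_j}\mu_j,\]
provided that $e^{-C_1}\le(1-\delta)^nc$.

If $k\ep_j<\delta$, then \eqref{eq:apriori} shows that $\chi_j-\psi_j\to-\infty$ as $\rho\to-\infty$. The open set $O=\{\chi_j>\psi_j\}$ is thus relatively compact in $U_j$, and the comparison principle gives
\[\int_Oe^{\chi_j}\mu_j\le\int_O(\beta+\ddc\chi_j)^n\le\int_O(\beta+\ddc\psi_j)^n=\int_Oe^{\psi_j}\mu_j.\]
This forces $O=\emptyset$. Hence $\psi_j\ge\chi_j\ge\delta\rho-C_\delta$.
\end{proof}

\subsection{Convergence of the potentials}
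Extend $\vp_0$ to a smooth function $\widetilde\vp$ on $\mathcal U$. The sets $\{\rho\ge-R\}$ are proper over $S$ and contained in $\mathcal U$, where $f$ is a submersion.

\subsubsection*{The lower bound}
Fix $\delta\in(0,1/4)$, and take $R$ so large that $\delta R\ge C_0+1+C_\delta$. Let $K_j=U_j\cap\{\rho\ge-R\}$. By \eqref{eq:MA0} and \eqref{eq:C0}, for $j$ large the form $\beta+\ddc\widetilde\vp$ is positive on $K_j$, and there
\[(\beta+\ddc\widetilde\vp)^n=(1+o(1))\,e^{\widetilde\vp}\mu_j,\qquad\rho-C_0-1\le\widetilde\vp\le C_0+1.\]
Consider on $K_j$ the function
\[h_j:=(1-2\delta)\widetilde\vp+2\delta\rho-\psi_j.\]
By Proposition \ref{prop:low} and the choice of $R$, we have $h_j\le0$ on $\{\rho=-R\}$. Suppose that $h_j$ has a positive maximum, attained at $x$. Then $x$ is an interior point, and $(1-2\delta)(\beta+\ddc\widetilde\vp)\le\beta+\ddc\psi_j$ at $x$. Taking $n$-th powers gives $\psi_j(x)\ge\widetilde\vp(x)+n\log(1-2\delta)-o(1)$. Therefore
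\[h_j(x)\le2\delta(\rho-\widetilde\vp)(x)-n\log(1-2\delta)+o(1)\le C\delta+o(1),\]
with $C$ independent of $\delta$ and $R$. In all cases $h_j\le C\delta+o(1)$ on $K_j$. Since $\delta$ can be taken arbitrarily small and $R$ arbitrarily large, we obtain
\begin{equation}\label{eq:liminf}
\psi_j\ge\widetilde\vp-o(1)\qquad\text{uniformly on compact subsets of }\mathcal U.
\end{equation}

\subsubsection*{The upper bound}
By \eqref{eq:MA0}, the set $U_0\cap\{\rho\ge-R\}$ carries all but an arbitrarily small part of the mass $v$ when $R$ is large. Comparing with \eqref{eq:MAj} and \eqref{eq:liminf}, we conclude that
\begin{equation}\label{eq:mass}
\vol(X_j,\Delta_j)\to v\qquad\text{and}\qquad\int_{U_j\cap\{\rho\ge-R\}}|e^{\psi_j}-e^{\widetilde\vp}|\,\mu_j\to0\quad\text{for every }R.
\end{equation}

Near $y$, choose holomorphic coordinates in which $f$ is the projection of a product with fibre a ball $\mathbb B\subset\CC^n$. The weights $\phi_j$ and $\phi_0$ become smooth strictly psh functions on $\mathbb B$. They solve one and the same equation
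\begin{equation}\label{eq:loc}
\det(\phi_{a\bar b})=c_ne^\phi.
\end{equation}
By \eqref{eq:mass}, the subharmonic functions $e^{\phi_j}$ converge in $L^1_{\rm loc}(\mathbb B)$ to the continuous function $e^{\phi_0}$. The mean value inequality then gives $\phi_j\le\phi_0+o(1)$ locally uniformly. Together with \eqref{eq:liminf}, this shows that $\phi_j\to\phi_0$ locally uniformly on $\mathbb B$.

\subsubsection*{Higher order estimates}
We use Savin's small perturbation theorem \cite[Theorem 1.1]{Sav}, as is done in \cite{CCH}. It concerns a degenerate elliptic equation which is smooth and uniformly elliptic near the $2$-jets of a given smooth solution. It states that any solution which is close enough to the given one in $L^\infty$ is close to it in $C^{2,\gamma}$ on a smaller ball. It applies to \eqref{eq:loc} and $\phi_0$, the determinant being extended by zero outside the positive cone. With Schauder estimates, we conclude that $\phi_j\to\phi_0$ smoothly near $y$.

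The point $y\in Y_0^\circ$ was arbitrary. As $\cY^\circ\to S$ is a submersion, there are smooth embeddings of an exhaustion of $Y_0^\circ$ into $Y_j^\circ\subset X_j^\circ$ which converge to the identity in $\cY^\circ$. They satisfy assertion (2) of Theorem A. Assertion (1) is in \eqref{eq:mass}, and (3) follows from Proposition \ref{prop:GH}. This proves Theorem \ref{thm:an}. \qed

\subsection{Proofs of Theorems A and C}

\begin{proof}[Proof of Theorem A]
By (B1), the number of components of $(X_j,\Delta_j)$ is bounded, and we may assume that it is constant. Treating the components one at a time, and taking the disjoint union of the limits, we reduce to the case of lc models.

Apply Proposition \ref{prop:seq}. Since $S$ is projective, a subsequence of $(t_j)$ converges to a point $0\in S$. By Theorem \ref{thm:an}, $(X_j,\Delta_j)$ converges geometrically to the stable pair $(Y_0,\Gamma_0)$. The coefficients of $\Gamma_0$ are sums of elements of $I$ and are at most $1$, so they lie in $I$. Finally $\vol(X_j,\Delta_j)\le\vol(Y_{t_j},\Gamma_{t_j})=\vol(Y_0,\Gamma_0)$.
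\end{proof}

\begin{proof}[Proof of Theorem C]
Let $Z\to Y$ be a log resolution, let $B$ be the reduced sum of the exceptional divisors and of the strict transform of $\Gamma$, and let $a$ be the function given by Lemma \ref{lem:def}. A divisor $E\in\Sigma_j$ satisfies $A_E(Z,B)\le A_E(Y,\Gamma)<1$, so $\Sigma_j\subset\Lambda$ by (iii). Put $a_j=\alpha_j$ on $\Sigma_j$ and $a_j=a$ elsewhere. Then $a_j\ge a$, and $R(a_j)$ is the ring in the statement.

The function $a_j$ has finite support. As in Step 3 above, $R(a_j)$ is the log canonical ring of a log smooth pair with rational coefficients in $[0,1]$. By the assumption on $\alpha_j$, for each small rational $\ep$ the hypotheses of Proposition \ref{prop:crit} hold when $j$ is large. The pair is then of log general type, and by (B3) it has a log canonical model $(X_j,\Delta_j)$. By Proposition \ref{prop:crit}, this is an $\ep_j$-filling of $(Y,\Gamma)$ with $\ep_j\to0$.

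For $E\in\Sigma_j$ we have $A_E(X_j,\Delta_j)\ge\alpha_j(E)>A_E(Y,\Gamma)$. So $G\ne0$ in \eqref{eq:G}, and the volume drops. Geometric convergence is Theorem \ref{thm:an} with $S$ a point.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Continuity on the moduli space}
Applied to trivial fillings, Theorem \ref{thm:an} shows that the K\"ahler-Einstein geometry varies continuously on every component of the moduli space of stable pairs, smoothable or not.

\begin{coro}\label{cor:fam}
Let $(\cY,\cD)\to S$ be a stable family over a variety. If $t_j\to t_0$ in $S$, then $(Y_{t_j},\Gamma_{t_j})$ converges geometrically to $(Y_{t_0},\Gamma_{t_0})$.
\end{coro}

\begin{proof}
It is enough to show that every subsequence has a further subsequence with this property. We may thus replace $S$ by a subvariety in which $(t_j)$ is generic, and then by a smooth proper generically finite cover over which the components of the generic fibre are geometrically irreducible. By properness, the lifted points subconverge to a point over $t_0$.

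By the criterion in (B4), the normalization of $(\cY,\cD)$ is a disjoint union of stable families whose general fibres are lc models. Normalizing does not change the sets $Y_t^\circ$ or their metrics. We conclude by Theorem \ref{thm:an}, with $X_j=Y_{t_j}$.
\end{proof}

\subsection{A uniform thick-thin decomposition}

\begin{coro}\label{cor:thick}
Given $n$, $I$, $V$ and $\eta>0$, there is $r>0$ with the following property. Every $n$-dimensional stable pair with coefficients in $I$ and volume at most $V$ contains a compact set $K\subset X^\circ$ such that
\begin{enumerate}
\item $\int_{X^\circ\setminus K}\om^n<\eta$;
\item at every point of $K$, the injectivity radius is at least $r$ and $|{\rm Rm}|\le r^{-2}$;
\item $K$ is covered by at most $V/v_0$ balls of radius $1/r$.
\end{enumerate}
\end{coro}

\begin{proof}
Otherwise there is a sequence of counterexamples with $r=1/j$. By Theorem A we may assume that it converges geometrically to $(X,\Delta)$, which has at most $V/v_0$ components. Choose a compact set $K_\infty\subset X^\circ$ whose complement has volume less than $\eta$. For $j$ large, $K=\iota_j(K_\infty)$ has the three properties, a contradiction.
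\end{proof}

\subsection{Accumulation points of volumes}
In hyperbolic geometry, the accumulation points of volumes are the volumes of cusped manifolds. Here is the corresponding statement. For surfaces, the accumulation points were characterized by Alexeev and Liu \cite{AL}.

\begin{coro}
Let $\mathcal V_n$ be the set of volumes of $n$-dimensional lc models with reduced boundary. A number $v$ is an accumulation point of $\mathcal V_n$ if and only if it is the volume of such a model $(Y,\Gamma)$ over which there are infinitely many divisors with $A_E(Y,\Gamma)<1$.
\end{coro}

\begin{proof}
Given distinct divisors $E_j$ of this kind, apply Theorem C with $\Sigma_j=\{E_j\}$ and $\alpha_j=1$. The resulting models have reduced boundary, and their volumes tend to $v$ strictly from below.

Conversely, take models $X_j$ whose volumes are different from $v$ and tend to $v$. We use the notation of the proof of Proposition \ref{prop:seq}, with $I=\{0,1\}$. Since $R(t_j,a_j)\ne R(t_j,a)$, there is $w_j\in\Lambda$ with $a_j(w_j)>A_{w_j}(Y_{t_j},\Gamma_{t_j})\ge a(w_j)$. Hence $a_j(w_j)=1$ and $a(w_j)=0$. For fixed $w$ we have $a_j(w)=a(w)$ eventually, so the $w_j$ take infinitely many values.

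By \eqref{eq:min}, applied to finitely many sections generating $lL$ over an affine base, the function $t\mapsto A_w(Y_t,\Gamma_t)$ is upper semicontinuous in the Zariski topology. A very general fibre therefore satisfies $A_{w_j}(Y_t,\Gamma_t)<1$ for all $j$, and it has volume $v$.
\end{proof}

\section{Outlook}\label{sec:outlook}

The constant $r$ in Corollary \ref{cor:thick} comes from a compactness argument and depends on $V$. For locally symmetric spaces, the Kazhdan-Margulis theorem provides a ball of definite size whatever the total volume. It is natural to ask whether every stable variety contains a unit ball whose volume is bounded from below in terms of the dimension alone, and whether such balls carry a definite fraction of the total volume. Our method does not answer this, since it starts from birational boundedness.

\end{document}
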